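# The typical number of critical points of mixed spherical spin glasses: a sharp threshold and a cubic law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Belius, Černý, Nakajima and Schmidt showed that a mixed spherical spin glass has only two critical points when the external field exceeds an explicit value $h_c$. They conjectured that $h_c$ is sharp. We prove this for every mixture: below $h_c$ there are exponentially many critical points with high probability. We also determine their typical growth rate, the quenched complexity, at both ends of the complex phase. At zero field it equals the annealed rate. Near $h_c$ it is strictly smaller and vanishes according to a universal cubic law. For a large class of mixtures we obtain its exact value on an interval of fields below $h_c$.

## 1. Introduction

Let $\xi(t)=\sum_{p\ge2}a_pt^p$ have nonnegative coefficients and radius of convergence greater than 1, with $a_p>0$ for some $p\ge3$. Let $H^0$ be the centered Gaussian field with covariance $\xi(x\cdot x')/N$. For a unit vector $u\in\mathbb R^N$ and $h\ge 0$, put
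$$H(x)=H^0(x)+h\,u\cdot x .$$
Let $\mathcal N$ be the number of critical points of $H$ on the unit sphere $S$. Write $\xi_1',\xi_1'',\dots$ for the derivatives of $\xi$ at 1, and set $h_c^2=\xi_1''-\xi_1'$. "Whp" means with probability tending to 1 as $N\to\infty$. Define
$$\underline\Sigma=\sup\{s:\mathcal N\ge e^{sN}\text{ whp}\},\qquad \overline\Sigma=\inf\{s:\mathcal N\le e^{sN}\text{ whp}\}.$$
When these agree, $N^{-1}\log\mathcal N$ converges in probability to their common value.

A linear term $a_1t$ in $\xi$ is also covered. Conditionally on it, the field is deterministic with strength tending to $(h^2+a_1)^{1/2}$, and our arguments allow $h$ to be replaced by a convergent sequence.

### Previous results

The mean of $\mathcal N$ is well understood [ABC, AB, F]. Belius, Černý, Nakajima and Schmidt [BCNS] proved that $\mathcal N=2$ whp for $h>h_c$, and that
$$\lim\frac1N\log\mathbb E\mathcal N=\begin{cases}\frac12\log\frac{\xi_1''}{\xi_1'}-\frac{h^2}{2\xi_1'},&h^2\le h_c^2\,\xi_1'/\xi_1'',\\[2pt] \frac12\big(\frac{h^2}{h_c^2}-1-\log\frac{h^2}{h_c^2}\big),&h_c^2\,\xi_1'/\xi_1''<h^2\le h_c^2.\end{cases}\tag{1.1}$$

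Results on typical counts in the complex phase concern zero field; see the survey [S3]. For pure models, concentration is known at low energies [S1, AG], and at all energies when $p\ge32$ [SZ]. For mixed models, second moments of certain counts of local maxima are known at exponential scale [BSZ, BS].

For $h<h_c$, Huang and Sellke obtained exponentially many *approximate* critical points. This partly addresses their question of whether the quenched trivial phase can be larger than the annealed one [HS, Question (2)]. Quenched complexities have been predicted by the replica method [RBBC, KK].

### Results

**Theorem 1 (sharp threshold).** For every $\xi$ and every $0\le h<h_c$, we have $\underline\Sigma>0$.

By [BCNS], $\overline\Sigma=0$ for $h\ge h_c$. So the number of critical points is typically exponential if and only if $h<h_c$.

**Theorem 2 (zero and weak field).** Suppose that one of the following holds:

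- $h=0$;
- $a_2=0$ and $h^2<\xi_1'/2$;
- $\xi$ is pure and $h^2<h_c^2\,\xi_1'/\xi_1''$.

Then
$$\underline\Sigma=\overline\Sigma=\frac12\log\frac{\xi_1''}{\xi_1'}-\frac{h^2}{2\xi_1'}.$$

For $q\in[0,1)$ define
$$\lambda=1-q,\qquad \kappa=\frac{\xi_1'-\xi'(q)}{\lambda},\qquad T=\frac{\xi_1''}{\kappa}-1,\qquad \beta=\frac{\xi_1''-\kappa}{\xi_1''+\xi''(q)}.\tag{1.2}$$
For $h$ slightly below $h_c$, the equation
$$h_c^2-h^2=(\xi_1''-\kappa)\big(1-\lambda(1-\beta)\big)\tag{1.3}$$
has a unique solution $q$ near 1. At this solution set
$$\Sigma_{\rm RS}=\tfrac12\big[\log(1+T)-T(1-\beta)\big].\tag{1.4}$$

**Theorem 3 (near the threshold).** Let $\Delta=(h_c^2-h^2)/\xi_1''>0$ be small enough, depending on $\xi$.

(a) For every $\xi$, we have $\underline\Sigma\ge\Sigma_{\rm RS}$, and both $\underline\Sigma$ and $\overline\Sigma$ equal
$$\frac{\Delta^3}{6}+O(\Delta^4).$$

(b) If
$$3(\xi_1''')^2<2\xi_1''\xi_1''''+6\xi_1''\xi_1''',\tag{1.5}$$
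then $\underline\Sigma=\overline\Sigma=\Sigma_{\rm RS}$.

By Cauchy–Schwarz, (1.5) holds whenever $\xi_1'''<4\xi_1''$. In particular it holds for every mixture of degree at most 5.

The annealed rate (1.1) vanishes quadratically at $h_c$, so near the threshold $\mathcal N$ is exponentially smaller than its mean. To my knowledge, Theorem 3 is the first rigorous evaluation for these models of a positive quenched complexity that differs from the annealed one. I do not determine the complexity at general intermediate fields.

### Method

The main tool is Proposition 6, which turns approximate critical points into exact ones. The relevant Hessians have no spectral gap, so the implicit function theorem does not apply. We combine a randomized form of the Hessian descent of [S2, MS] with a conditional second moment whose ratio is close to 1.

The lower bound in Theorem 3 uses Bolthausen's iterative conditioning [Bo]. The upper bound adapts Mourrat's contact-point argument [M] and uses Panchenko's synchronization theorem [P]. Formula (1.4) was suggested by the replica-symmetric ansatz in the approach of [RBBC, KK], which the proofs do not use.

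Constants $c,C$ do not depend on $N$. The limit $N\to\infty$ is always taken first.

## 2. Regularity and a local volume bound

For a smooth function $F$ and $x\neq0$, write
$$\mu_F(x)=\frac{x\cdot\nabla F(x)}{|x|^2},\qquad g_F=\nabla F-\mu_Fx,\qquad A_F=\nabla^2F-\mu_FI .$$
On $S$, the vector $g_F$ is the spherical gradient. The compression $A_F^S$ of $A_F$ to $x^\perp$ is the spherical Hessian.

Let $\mathrm{sc}$ be the semicircle law of variance $\xi_1''$. The function $\mathcal D(\mu)=\int\log|t-\mu|\,\mathrm{sc}(dt)$ is Lipschitz and satisfies
$$\mathcal D(\mu)\le\tfrac12\log\xi_1''-\tfrac12+\frac{\mu^2}{4\xi_1''},\qquad\text{with equality if }|\mu|\le2\sqrt{\xi_1''}.\tag{2.1}$$

Call $F$ *regular*, with constant $C_0$, if:

- its derivatives of orders 1 to 4 have operator norm at most $C_0$ on a fixed ball of radius slightly greater than 1;
- for every $x\in S$, the spectral distribution of $\nabla^2F(x)$ is within Kolmogorov distance $C_0N^{-1/5}$ of $\mathrm{sc}$.

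The field $H$ is regular whp. The derivative bounds are standard [BSZ, HS]. At a fixed $x$, the Hessian on $x^\perp$ is a GOE matrix, whose mean spectral distribution is within $O(N^{-1/4})$ of $\mathrm{sc}$ [Ba]. Gaussian concentration for smoothed counting functions bounds the failure probability by $e^{-cN^{6/5}}$. This survives a union bound over a net of mesh $1/N$.

We will twice use the following fact.

**(R)** Adding a function of at most four linear forms, with bounded derivatives, preserves regularity with a larger constant. Indeed, it changes each Hessian by a matrix of rank at most 4.

Let $\varphi_\vartheta$ be the density of $N(0,\vartheta^2I/N)$ in dimension $N-1$.

**Lemma 4.** Let $F$ be regular, let $\ell>0$ be small, and let $N^{-7}\le\vartheta\le\ell^2$. For large $N$ and every $v\in S$,
$$\int_{S\cap B(v,\ell)}\varphi_\vartheta(g_F)\,\mathbf 1\{|g_F|\le2\vartheta\}\,dx\le\exp\big(-N\mathcal D(\mu_F(v))+CN\sqrt\ell\big).$$

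*Proof.* Let $\mathcal A=S\cap\{|g_F|\le2\vartheta\}$, let $x\in\mathcal A$, and let $\varrho\ge\vartheta^{2/3}$. Parametrize $\mathcal A\cap B(x,\varrho)$ by the projection $z$ onto $x^\perp$. Taylor's formula gives $|A_F^S(x)z|\le C\varrho^{3/2}$.

Hence $z$ lies within $\varrho/10$ of the spectral subspace of $A^S_F(x)$ for $[-C\sqrt\varrho,C\sqrt\varrho]$. This subspace has dimension at most $CN(\sqrt\varrho+N^{-1/5})$. So $\mathcal A\cap B(x,\varrho)$ is covered by $\exp(CN(\sqrt\varrho+N^{-1/5}))$ balls of radius $\varrho/2$ centered in $\mathcal A$. Iterating $O(\log N)$ times, we cover the domain by $e^{CN\sqrt\ell}$ such balls of radius $\vartheta^{2/3}$.

Take one of these balls, with center $x$, and put $A=A^S_F(x)$. On its intersection with $\mathcal A$,
$$|g_F|^2\ge|g_F(x)+Az|^2+\vartheta|z|^2-C\vartheta^{7/3}.$$
Gaussian integration bounds its contribution by $e^{CN\vartheta^{1/3}}\det(A^2+\vartheta)^{-1/2}$. By regularity,
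$$\tfrac1{2N}\log\det(A^2+\vartheta)\ge\mathcal D(\mu_F(x))-CN^{-1/5}\log N .$$
Since $|\mu_F(x)-\mu_F(v)|\le C\ell$, the lemma follows. ∎

## 3. From approximate to exact critical points

### 3.1 Descent steps

**Lemma 5.** Fix $q_0,\kappa_0>0$. There are constants $c,C$, and for each small fixed $\eta>0$ a constant $c_\eta>0$, such that whp the following holds for all $x$ with $q=|x|^2\in[q_0,1]$, all unit $e\perp x$, and all $|\mu|\le2\sqrt{\xi''(q)}$.

(a) There is a subspace of dimension at least $c_\eta N$ whose unit vectors $\zeta$ satisfy
$$|(\nabla^2H-\mu)\zeta|\le2\eta,\qquad\nabla^3H[e,\zeta,\zeta]\le-c\eta^{3/4},\qquad\Big|\nabla^3H[x,\zeta,\zeta]-\frac{q\xi'''(q)}{\xi''(q)}\mu\Big|\le C\eta .$$

(b) If $|\mu|\le2\sqrt{\xi''(q)}-\kappa_0$, there is a subspace of dimension at least $c\eta N$ whose unit vectors satisfy $|(\nabla^2H-\mu)\zeta|\le2\eta$ and $\nabla^3H[e,\zeta,\zeta]\le-c\sqrt\eta$.

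All derivatives are evaluated at $x$.

*Proof.* Fix $x,e,\mu$ and compress the following matrices to $\{x,e\}^\perp$:
$$W_1=\nabla^2H,\qquad W_2=\nabla^3H[e],\qquad W_3=\nabla^3H[x]-\frac{q\xi'''(q)}{\xi''(q)}W_1.$$
Differentiating the covariance shows that they are independent multiples of GOE matrices. The first two have off-diagonal variances $\xi''(q)/N$ and $\xi'''(q)/N$.

Let $\omega N$ be the dimension of the spectral subspace of $W_1$ for $[\mu-\eta,\mu+\eta]$. By the semicircle law, $\omega\ge c\eta^{3/2}$ in case (a) and $\omega\ge c\eta$ in case (b).

The compression of $W_2$ to this subspace is again GOE. Its lowest quarter of eigenvalues lie below $-c\sqrt\omega$, and we pass to the corresponding subspace. In case (a), we compress $W_3$ to it and keep the spectral subspace for $[-\eta,\eta]$. Finally we impose $\zeta\perp\nabla^2H\,x$ and $\zeta\perp\nabla^2H\,e$.

Each spectral assertion fails with probability at most $e^{-c'N^2}$, where $c'=c'(\eta)>0$. A net of constant mesh in $(x,e,\mu)$ and the derivative bounds give uniformity. ∎

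Let $F$ have bounded derivatives, and let $g,\mu,A$ be its data at $x$. Take a unit vector $\zeta\perp x,g,Ax,Ag$ and put $x'=x+\sqrt\theta\,\zeta$. Then $|x'|^2=|x|^2+\theta$. Expanding $\nabla F(x')-\mu x'$ gives
$$|g_F(x')|^2\le|g|^2+\theta\big(|A\zeta|^2+\nabla^3F[g,\zeta,\zeta]\big)+C\theta^{3/2},\tag{3.1}$$
$$\mu_F(x')=\mu+\frac\theta{|x|^2}\Big(\zeta\cdot A\zeta+\tfrac12\nabla^3F[x,\zeta,\zeta]\Big)+O(\theta^{3/2}).\tag{3.2}$$

A *descent* from $x_0$ iterates this step. At step $j$ we take a subspace from Lemma 5 with $e=g/|g|$, where $e$ is arbitrary if $g=0$. We impose the orthogonality conditions above and $\zeta\perp x_0$, and choose $\zeta$ uniformly on the remaining unit sphere. If the remaining dimensions are at least $n_j$, the total displacement $M$ satisfies
$$\mathbb E\,e^{a\cdot M}\le\exp\Big(\tfrac12|a|^2\sum_j\theta/n_j\Big),\tag{3.3}$$
where the expectation is over the steps.

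After inserting Lemma 5, the right side of (3.1) is convex in $|g|$. To propagate a bound $|g|\le\epsilon_j$, it therefore suffices to check $|g|=\epsilon_j$ and $|g|=0$. The second case is automatic for small $\theta$.

### 3.2 The existence theorem

**Proposition 6.** Let $\kappa_0>0$. For every small enough $s>0$ there is $\epsilon_0>0$ with the following property. Suppose that whp there are $n_N$ points $x$, at mutual distances at least $5s$, with
$$|x|^2=1-s^2,\qquad|g_H(x)|\le\epsilon_0,\qquad|\mu_H(x)|\le2\sqrt{\xi_1''}-\kappa_0 .$$
Then $\mathcal N\ge n_N/2$ whp.

*Proof.* Fix $p\ge3$ with $a_p>0$. For small $\delta>0$ write
$$H=H'+\delta X+N^{-1}X',$$
where the three fields are independent and $X,X'$ have covariance $(x\cdot x')^p/N$. Put $L=\log(1/\delta)$. Constants below may depend on $s$ but not on $\delta$.

The hypothesis holds for $H'$ up to errors $O(\delta)$. Choose the $n_N$ points as a function of $H'$, and let $x_0$ be a uniformly chosen one. We will prove that
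$$\mathbb P\big(H\text{ has a critical point on }S\text{ within }2s\text{ of }x_0\big)\ge1-C/L-o(1).\tag{3.4}$$
Markov's inequality, followed by $\delta\downarrow0$, then proves the proposition.

Let $P$ be the projection onto $x_0^\perp$, and set
$$Y=X\circ P,\qquad K=H'+\delta(X-Y),\qquad K'=K+N^{-1}X'.$$
Given $x_0$, the fields $K,X',Y$ are independent, and $H=K'+\delta Y$. We work on the high-probability event, determined by $(H',x_0,K,X')$, on which the following hold: $K$ is within $C\delta$ in $C^4$ both of $H'$ and of a regular function, Lemma 5 holds for $H'$, and $X'$ has bounded derivatives.

**Step 1: descent to the sphere.** Run a descent for $K$ from $x_0$. Use Lemma 5(b) for $H'$ with
$$\eta_j=\alpha\tau_j,\qquad\tau_j=1-|x_j|^2+\delta^{8/9}.$$
Since $\eta_j\gg\delta$, its conclusions also hold for $K$, with adjusted constants. By (3.2), $\mu_K$ changes by $O(s^2)$, so it stays in the range of Lemma 5(b).

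For a small constant $\alpha$,
$$C\alpha^2\tau^2-c\,\alpha^{3/2}\tau^2\le-4\alpha^2\tau^2.$$
So (3.1) propagates the bound $|g_K(x_j)|\le\alpha\tau_j^{3/2}$ when $\theta$ is small. The bound holds initially if $\epsilon_0=\alpha s^3/2$.

The descent ends at $v=x_0+M\in S$, with $M\perp x_0$, $|M|=s$ and $|g_K(v)|\le\delta^{4/3}$. Moreover $\sum_j\theta/n_j\le CL/N$.

**Step 2: a Gaussian cloud around $v$.** For $x\in S$ near $v$, put
$$n_x=Px/|Px|,\qquad\sigma_x^2=p\,\delta^2|Px|^{2p-2},\qquad\vartheta=N^{-7}.$$
Let $e_x$ be a unit tangent vector at $x$ in the plane spanned by $x_0$ and $x$. Let $W$ be an independent $N(0,I/N)$ vector in $x^\perp$. Then $g_{\delta Y}(x)+\vartheta W$ has covariance $\Gamma_x/N$, where
$$\Gamma_x=\sigma_x^2\big(I+(b_x-1)e_xe_x^T\big)+\vartheta^2I,\qquad b_x=p(1-|Px|^2)\in[1,p].$$
Let $p_x=\mathbb E_Y\,\varphi_\vartheta(g_H(x))$. This is the density of that Gaussian vector at $-g_{K'}(x)$.

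Form $\tilde A$ from $A_K^S(v)$ by replacing each eigenvalue of modulus less than $\delta^{1/3}$ with $\delta^{1/3}$. At most $C\delta^{1/3}N$ eigenvalues are changed, and
$$|\det\tilde A|\le\exp N\big(\mathcal D(\mu_K(v))+C\delta^{1/3}\big).$$
Sample $G\sim N(0,I/N)$ in $v^\perp$ and set
$$z=\sigma_v\tilde A^{-1}G,\qquad x=\frac{v+z}{|v+z|}.$$

Call $G$ *typical* if $|G|\le2$, $|G\cdot e_v|\le\delta$, and its projection onto the modified eigenspace has norm at most $C\delta^{1/6}$. This holds whp. For typical $G$ we have $|z|\le C\delta^{2/3}$, and Taylor's formula gives
$$g_{K'}(x)=\sigma_v\big(G+O(\delta^{1/6})\big),\qquad y_x:=\sigma_x\Gamma_x^{-1}g_{K'}(x)=G+O(\delta^{1/6}).\tag{3.5}$$
Consequently, for typical $G$, the density $\nu_v$ of $x$ satisfies
$$\nu_v(x)/p_x\le\exp N\big(\mathcal D(\mu_K(v))+C\delta^{1/6}\big).\tag{3.6}$$

Call $x$ *good* if $|g_H(x)|\le2\vartheta$ and $\|A^S_H(x)^{-1}\|\le N^3$. If $H$ is regular, the Newton–Kantorovich theorem gives an exact critical point within $CN^{-4}$ of every good point. Define
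$$f_v=\mathbf 1\{H\text{ regular}\}\;\mathbb E_G\Big[\mathbf 1\{G\text{ typical},\ x\text{ good}\}\,\frac{\varphi_\vartheta(g_H(x))}{p_x}\Big],\qquad \bar f=\mathbb E_Mf_v .$$
By Cauchy–Schwarz, (3.4) follows once we show that $\mathbb E\bar f\to1$ and $\mathbb E\bar f^{\,2}\le1+C/L+o(1)$. Lemma 4 and (3.6) give the deterministic bound
$$f_v\le e^{CN\delta^{1/6}}.\tag{3.7}$$

**Step 3: first moment.** Tilting by $\varphi_\vartheta(g_H(x))/p_x$ conditions $(Y,W)$ on the event $g_H(x)+\vartheta W=0$. It leaves the law of the other variables unchanged.

By Gaussian regression, the conditioned $Y$ is an unconditioned copy plus a function $w\mapsto(a\cdot w)(n_x\cdot w)^{p-1}$, where $|a|\le C$ whp. The vector $W$ changes by $o(1)$. By (R), under the tilt $H$ is regular and $|g_H(x)|\le2\vartheta$ whp.

The point $x$ does not depend on $X'$, and the tilt involves $X'$ only through $\nabla X'(x)$. So $NA^S_H(x)$ is a fixed multiple of a GOE matrix plus an independent symmetric matrix. For such a sum, the expected number of eigenvalues in an interval $\mathcal I$ is at most $CN|\mathcal I|$ [APSSS]. Hence $x$ is good whp under the tilt, and $\mathbb E\bar f\to1$.

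**Step 4: second moment.** Take two independent copies $(M,G)$ and $(M',G')$, giving points $x$ and $x'$. By (3.3), the event $|M\cdot M'|>s^2L^{-3}$ has probability at most $2e^{-cNL^{-7}}$. By (3.7), it contributes $o(1)$ to $\mathbb E\bar f^{\,2}$.

Off this event, and for typical $G,G'$, the overlap $t=n_x\cdot n_{x'}$ satisfies $|t|\le2L^{-3}$. Dropping the remaining indicators, it suffices to bound the average of
$$\mathcal R=\frac{\mathbb E_Y[\varphi_\vartheta(g_H(x))\,\varphi_\vartheta(g_H(x'))]}{p_x\,p_{x'}}.$$
This is a joint Gaussian density divided by the product of its marginals. The cross-covariance of $\delta\nabla Y(x)$ and $\delta\nabla Y(x')$ is
$$\frac{\sigma_x\sigma_{x'}}N\big[t^{p-1}P+(p-1)t^{p-2}\,n_{x'}n_x^T\big].$$

For two standard Gaussian vectors with cross-covariance $R$ satisfying $\|R\|\le\frac12$, the logarithm of the density ratio at $(w,w')$ is at most $\|R\|_{HS}^2+w\cdot Rw'$. This follows from the inequality $\mathcal C^{-1}\succeq2I-\mathcal C$ for the joint covariance $\mathcal C$. Put $a=y_x\cdot n_{x'}$ and $a'=y_{x'}\cdot n_x$. Using (3.5), we obtain
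$$\log\mathcal R\le Ct^2+CNt^2\big(t^2+|G\cdot PG'|+\delta^{1/6}\big)+CN|t|(a^2+a'^2).$$

If $|G\cdot PG'|\le L^{-2}$, this is at most
$$CL^{-6}+CNL^{-2}(t^2+a^2+a'^2).$$
Each of $t,a,a'$ is bounded in modulus by $C|w\cdot(M+z)|$ for one of the two copies, where $w$ is a bounded vector determined by the other copy. By (3.3) and $\|\sigma_v\tilde A^{-1}\|\le1$, such a variable is sub-Gaussian with variance parameter $CL/N$. Hölder's inequality therefore bounds the contribution of this case by $1+C/L$.

The event $|G\cdot PG'|>L^{-2}$, with $G$ typical, has probability at most $2e^{-cNL^{-4}}$. On it, the bound on $\log\mathcal R$ increases by at most $CNL^{-6}$. By Cauchy–Schwarz it contributes $o(1)$. This proves (3.4). ∎

### 3.3 Proof of Theorem 1

The case $h=0$ is part of Theorem 2, so let $0<h<h_c$. Choose $q_c\in(0,1)$ with $q_c\xi''(q_c)-\xi'(q_c)=h^2$. The model restricted to the sphere $|x|^2=q_c$ is then exactly at its threshold.

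For small $\iota>0$, let $x_0$ maximize $H+\iota\,u\cdot x$ on that sphere, and put $f=\xi'(q_c)+(h+\iota)^2$. By [BCNS, Theorem 1.1], in probability,
$$u\cdot x_0\to(h+\iota)\sqrt{q_c/f},\qquad\mu_{H+\iota u\cdot x}(x_0)\to\frac{f+q_c\xi''(q_c)}{\sqrt{q_cf}}=2\sqrt{\xi''(q_c)}+O(\iota^2).$$
Define $k(x)=\mu_H(x)/\big(2\sqrt{\xi''(|x|^2)}\big)$. Removing the extra field, we find that whp
$$|g_H(x_0)|\le\iota,\qquad 0\le k(x_0)\le1-c_1\iota .$$

Fix $\iota$ small and put $\kappa_0=c_1\iota\sqrt{\xi_1''}$. Take a small $s$ and $\epsilon_0\le\iota^2$ from Proposition 6. Run a descent for $H$ from $x_0$ to squared radius $1-s^2$, using Lemma 5(a) with
$$\eta_j=\max\{(\iota^{1/4}-\alpha j\theta)_+^4,\ \epsilon_0\}.$$

For small $\alpha$ and $\iota$ we have $4\eta_j^2-c\eta_j^{7/4}\le-9\alpha\eta_j^{7/4}$. So (3.1) propagates $|g_H(x_j)|\le\eta_j$.

By (3.2) and the last estimate in Lemma 5(a),
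$$|k(x_{j+1})-k(x_j)|\le C\theta\eta_j+C\theta^{3/2}.$$
The total change in $k$ is therefore $O(\iota^{5/4})$ for small $\theta$. Hence $|k|\le1-c_1\iota/2$ throughout, and Lemma 5(a) remains applicable.

The endpoint satisfies the three conditions of Proposition 6. By (3.3), two independent descents have $|M\cdot M'|\le|M|^2/2$ except with probability $2e^{-c_2N}$. So the endpoints of $e^{c_2N/3}$ independent descents are whp $5s$-separated. Proposition 6 completes the proof. ∎

## 4. The lower bounds in Theorems 2 and 3

In this section $\Sigma$ denotes either the value in Theorem 2 or $\Sigma_{\rm RS}$.

**Proposition 7.** Under the hypotheses of Theorem 2 or Theorem 3, there is $\mu$ with $|\mu|<2\sqrt{\xi_1''}$ for which the following holds. For small $\ell$ and every $\epsilon>0$, whp there are at least $e^{N(\Sigma-C\sqrt\ell)}$ points of $S$, at mutual distances at least $\ell$, with $|\nabla H(x)-\mu x|\le\epsilon$.

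The hypotheses persist for the rescaled field $H(\sqrt{1-s^2}\,\cdot)$ when $s$ is small. The proof gives constants uniform in such $s$, and $\mu,\Sigma$ are continuous in $s$. Apply Proposition 7 to the rescaled field with $\ell=6s$, then apply Proposition 6, and let $s\downarrow0$. This gives $\underline\Sigma\ge\Sigma$. Together with (1.1) and Markov's inequality, it proves Theorem 2.

We prove Proposition 7 by a second moment computation on a band around a suitable center $m$.

### 4.1 Parameters

For $Q=\begin{pmatrix}c&r\\r&d\end{pmatrix}$ define
$$\Xi(Q)=d\,\xi'(c)+r^2\xi''(c),\qquad\nabla\Xi(Q)=\begin{pmatrix}d\xi''(c)+r^2\xi'''(c)&r\xi''(c)\\r\xi''(c)&\xi'(c)\end{pmatrix}.$$
With $\mathbf e_p=\sum_{i=1}^pe_1^{\otimes(i-1)}\otimes e_2\otimes e_1^{\otimes(p-i)}$, we have
$$\Xi(Q)=\sum_pa_p\langle\mathbf e_p,Q^{\otimes p}\mathbf e_p\rangle.\tag{4.1}$$
So at a positive semidefinite (PSD) matrix, all derivatives of $\Xi$ in PSD directions are nonnegative.

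Take $q=0$ for Theorem 2, and take $q$ from (1.3) for Theorem 3. Multiply $H$ by a constant so that $\kappa=1$. Derivatives of $\xi$ without an argument are evaluated at $q$. Put $f=h^2+\xi'$. In both cases
$$\Sigma=\tfrac12\big[\log\xi_1''-(f-q)/\lambda\big].$$

For the rest of this subsection consider Theorem 3. Equation (1.3) reads $f=q+\lambda\beta(1+\xi'')$. Taylor expansion gives
$$\xi_1''=1+T,\qquad\xi''=1-T+O(T^2),\qquad\lambda\xi'''=2T+O(T^2),\qquad\beta=\tfrac T2+O(T^3).$$
In particular $T=\Delta+O(\Delta^2)$ and $\Sigma_{\rm RS}=T^3/6+O(T^4)$.

Define $\rho>0$, $r$, $d$ and $\mu$ by $r=-\beta\rho$, $\mu=2\xi_1''(r+\rho)$, and
$$d(q-f\xi'')=r^2\big(f\xi'''+1-(\xi'')^2\big),\qquad\lambda^2d=f-\rho^2(q+2\lambda\beta).\tag{4.2}$$
These two equations are linear in $(d,\rho^2)$. Since $q-f\xi''=T+O(T^2)$, they give
$$\rho=1+O(T^3),\qquad\lambda d=\tfrac12T^2+O(T^3),\qquad\frac{\mu^2}{4\xi_1''}=1-\tfrac34T^2+O(T^3)<1.\tag{4.3}$$

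Set
$$\bar Q=\begin{pmatrix}q&r\\r&d\end{pmatrix}\succ0,\qquad\mathsf L=\begin{pmatrix}\lambda&\rho\\\rho&(\rho^2-1)/\lambda\end{pmatrix},\qquad\Psi(Q)=\mathsf L\big(\nabla\Xi(Q)+h^2E_{22}\big)\mathsf L ,$$
where $E_{ii}=e_ie_i^T$. Then $\Psi(\bar Q)=\bar Q$. To see this, compare $\mathsf L^{-1}\bar Q\,\mathsf L^{-1}$ with $\nabla\Xi(\bar Q)+h^2E_{22}$. Their $(2,2)$ entries and determinants agree by (4.2). Their off-diagonal entries then agree by (1.3).

**Lemma 8.** For small $T$, the iterates $Q_j=\Psi^j(0)$ converge to $\bar Q$.

*Proof.* By (4.1), the iterates increase to a fixed point $Q_*\preceq\bar Q$. By convexity along PSD directions, $D=\bar Q-Q_*$ satisfies
$$D\preceq\Psi'(\bar Q)D=BDB^T+\nu D_{11}\,\mathsf LE_{11}\mathsf L,$$
where
$$B=\sqrt{\xi''}\,\mathsf L\begin{pmatrix}r\xi'''/\xi''&1\\1&0\end{pmatrix},\qquad\nu=d\xi'''+r^2\Big(\xi''''-\frac{(\xi''')^2}{\xi''}\Big).$$
We have $\det B=\xi''<1$ and $\operatorname{tr}B=2\sqrt{\xi''}\,(1-T^2/2+O(T^3))$. So $B$ has spectral radius less than 1. Iterating the inequality gives
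$$D\preceq\nu D_{11}\sum_{j\ge0}B^j\mathsf LE_{11}\mathsf L(B^T)^j .$$

The numbers $x_j=\lambda^{-1}(B^j\mathsf Le_1)_1$ satisfy $x_{j+1}=(\operatorname{tr}B)x_j-\xi''x_{j-1}$, with initial values $x_0=1$ and $x_{-1}=0$. Therefore
$$\sum_jx_j^2=\frac{1+\xi''}{(1-\xi'')\big((1+\xi'')^2-(\operatorname{tr}B)^2\big)}=\frac{2+O(T)}{5T^3}.$$
Since $\lambda^2\nu=T^3+O(T^4)$, we get $D_{11}\le(\frac25+O(T))D_{11}$. Hence $D_{11}=0$, and then $D=0$. ∎

### 4.2 Construction of the center

For a subspace $V$ with projection $P_V$, let $\mathcal F_V$ be generated by $(\nabla H^0(x))_{x\in V}$. Set
$$\tilde H_V(x)=H^0(x)-H^0(P_Vx)-\nabla H^0(P_Vx)\cdot(x-P_Vx).$$
Given $\mathcal F_V$, this field is centered Gaussian with covariance
$$N^{-1}\big[\xi(c)-\xi(c_V)-\xi'(c_V)(c-c_V)\big],\qquad c=x\cdot x',\quad c_V=P_Vx\cdot P_Vx'.\tag{4.4}$$
By induction, the same holds along any chain $V_0=\operatorname{span}(u)\subset V_1\subset\cdots\subset V_n$ of bounded dimension in which $V_{j+1}$ is determined by the information revealed up to $V_j$.

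Write $P_j=P_{V_j}$ and $P_{-1}=0$. For $x\in V_n$ define
$$\mathsf g(x)=\sum_{j\le n}(I-P_j)\big[\nabla H^0(P_jx)-\nabla H^0(P_{j-1}x)\big].$$
Extending the chain does not change $\mathsf g(x)$. Given the past, the $j$-th summand has i.i.d. centered Gaussian coordinates in $V_j^\perp$, with covariance $[\xi'(P_jx\cdot P_jx')-\xi'(P_{j-1}x\cdot P_{j-1}x')]/N$. Also, $H^0$ on $V_0$ and $\tilde H_{V_{j-1}}$ on $V_j$ are $o(1)$. The law of large numbers and telescoping give
$$\mathsf g(x)\cdot\mathsf g(x')=\xi'(x\cdot x')+o(1),\qquad u\cdot\mathsf g(x)=0,\qquad H^0(x)=x\cdot\mathsf g(x)+o(1).\tag{4.5}$$
The errors tend to 0 in probability, in $C^2$ on the unit ball of $V_n$.

For Theorem 3, start from $m_0=y_0=0$ and iterate
$$G_j=hu+\mathsf g(m_j),\qquad J_j=D\mathsf g(m_j)y_j,\qquad V_{j+1}=\operatorname{span}(V_j,G_j,J_j),$$
$$m_{j+1}=\lambda J_j+\rho G_j,\qquad y_{j+1}=(\rho m_{j+1}-G_j)/\lambda .$$
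By (4.5) and induction, the matrix of inner products between $(m_i,y_i)$ and $(m_j,y_j)$ converges to $Q_{\min(i,j)}$. By Lemma 8, successive iterates are close when $j$ is large.

Fix a large $n$ and put $m=m_n$, $y=y_n$, $V=V_{n+1}$. The vectors $\nabla H(m)$ and $G_n$ have the same component orthogonal to $V_n$, so $\nabla H(m)\in V$. For $a\in V_n$, (4.5) gives
$$a\cdot\nabla H(m)=a\cdot G_n+m\cdot D\mathsf g(m)a+o(1).$$
Substitute $m\approx\lambda J_n+\rho G_n$ in the last inner product, and use $G_n\approx\rho m-\lambda y$. Up to errors that vanish as $n\to\infty$, we find that $(m,y)$ has Gram matrix $\bar Q$ and
$$\nabla H(m)=\big[\rho(1+\xi'')+\lambda r\xi'''\big]m-\lambda(1-\xi'')y.\tag{4.6}$$

For Theorem 2, take $V=V_0$, $m=0$, $y=-hu$, $d=h^2$ and $r=\rho=\mu=0$. Then (4.6) holds exactly, because $h\xi''(0)=0$.

### 4.3 Moments on the band

Condition on $\mathcal F_V$. Let
$$\mathcal B=\{\sigma=m+\tau\in S:\ \tau\perp V+\nabla^2H(m)V\}.$$
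On $\mathcal B$ we have $\nabla H(\sigma)=\nabla H(m)+\nabla\tilde H_V(\sigma)$. For a small constant $\vartheta\le\ell^2$, let $Z$ be the volume of
$$\{\sigma\in\mathcal B:|\nabla H(\sigma)-\mu\sigma|\le\vartheta\},$$
divided by the volume of a ball of radius $\vartheta$ in $\mathbb R^N$. Below, "$\approx$" and "$\lesssim$" ignore factors $e^{\epsilon'N}$, where $\epsilon'\to0$ as $\vartheta\to0$ and $n\to\infty$.

Let $\sigma_i=m+\tau_i\in\mathcal B$ with $\tau_1\cdot\tau_2=\lambda t$, and write
$$\phi(t)=\frac{\xi'(q+\lambda t)-\xi'}\lambda,\qquad E(t)=\lambda\big(\phi(t)-t\xi''\big),\qquad\xi''_{[t]}=\xi''(q+\lambda t).$$
Let $\hat y_i=y'+v_i$, with $y'\in V$, $v_i\perp V$, $y'\cdot m=r'$ and $v_1\cdot\tau_2=v_2\cdot\tau_1=\rho'$. Differentiating (4.4) gives
$$\begin{aligned}N\operatorname{Cov}\big(\hat y_1\cdot\nabla\tilde H_V(\sigma_1),\ \hat y_2\cdot\nabla\tilde H_V(\sigma_2)\big)={}&\lambda\phi(t)\,v_1\cdot v_2+|y'|^2E(t)+\xi''_{[t]}\rho'^2\\&+2r'\rho'(\xi''_{[t]}-\xi'')+r'^2(\xi''_{[t]}-\xi''-\lambda t\xi''').\end{aligned}\tag{4.7}$$

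**First moment.** The matrix $N\operatorname{Cov}(\nabla\tilde H_V(\sigma))$ is bounded below uniformly in $N$, because $\tilde H_V$ contains independent terms of degrees 2 and 3 in $\tau$. It equals $\lambda I$ outside a space of bounded dimension. So the density of $\nabla H(\sigma)$ at $\mu\sigma$ is $\approx(N/2\pi\lambda)^{N/2}e^{-NI}$, where
$$I=\sup_{\hat y}\Big[\hat y\cdot(\mu\sigma-\nabla H(m))-\tfrac N2\operatorname{Var}\big(\hat y\cdot\nabla\tilde H_V(\sigma)\big)\Big].$$

Our parameters satisfy $\mu=\rho(1+\xi'')+(\xi_1''-\xi'')(r+\rho)$. With (4.6) and (4.7), this shows that the supremum is attained at $\hat y=y+(\rho/\lambda)\tau$. Thus
$$2I=\lambda d-\lambda(d\xi''+r^2\xi''')+\rho^2(1+\xi'')+(\xi_1''-\xi'')(r+\rho)^2=\frac{f-q}\lambda+\frac{\mu^2}{2\xi_1''}.$$
The second equality uses (4.2) and the $(1,1)$ entry of $\Psi(\bar Q)=\bar Q$, which reads $q=\lambda^2(d\xi''+r^2\xi''')+2\lambda\rho r\xi''+\rho^2f$. By (2.1),
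$$\mathbb EZ\approx e^{N(\Sigma-\mathcal D(\mu))}.\tag{4.8}$$

**Second moment.** Fix $t$ with $|t|\le1-\ell^2/2$. Exponential tilting shows that pairs with overlap $t$ contribute $\lesssim(\mathbb EZ)^2e^{NJ(t)}$ to $\mathbb EZ^2$, where
$$J(t)=\tfrac12\log\frac{1-t^2}{1-\phi(t)^2}+2I+\sum_i\hat y_i\cdot(\nabla H(m)-\mu\sigma_i)+\tfrac N2\operatorname{Var}\Big(\sum_i\hat y_i\cdot\nabla\tilde H_V(\sigma_i)\Big).$$
Here $\hat y_1,\hat y_2$ may be any bounded test vectors.

**Lemma 9.** The test vectors can be chosen so that $J(t)\le0$ for all $|t|<1$.

*Proof.* For Theorem 2 take $\hat y_i=y/(1+\phi)$. Then
$$J=\tfrac12\log\frac{1-t^2}{1-\phi^2}+h^2\frac{\phi}{1+\phi}.$$
We treat the three cases in turn.

- If $h=0$, use $|\phi|\le|t|$.
- If $a_2=0$, then $|\phi|\le t^2$. So the first term is at most $-\frac12\log(1+|\phi|)$, which suffices when $h^2\le\frac12$.
- If $\phi=t^{p-1}$, the AM–GM inequality gives $(1-\phi^2)/(1-t^2)\ge1+(p-2)|\phi|$. Now use $\log(1+x)\ge2x/(2+x)$ and $h^2\le(p-2)/(p-1)$.

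For Theorem 3, put
$$\psi=\frac{t-\phi(t)}{1-t^2}=\frac{Tt}{1+t}\big(1+O(T)\big),\qquad\kappa_\pm=\frac{1\pm\phi}{1\pm t}=1+t\psi\mp\psi .$$
The error is uniform in $t$, by the power series of $\phi$.

Let $y_\perp$ be the part of $y$ orthogonal to $m$. Take
$$\hat y_i=y-\frac{E(t)}{E(1)+E(t)}\,y_\perp+v_i,$$
where $v_i\in\operatorname{span}(\tau_1,\tau_2)$ satisfies $v_i\cdot\tau_i=\rho+a$ and $v_i\cdot\tau_{3-i}=b$. By (4.7) and the stationarity of the one-point optimizer,
$$\begin{aligned}J={}&-\tfrac12\log(\kappa_+\kappa_-)+|y_\perp|^2\frac{E(1)E(t)}{E(1)+E(t)}+(1+\xi_1'')a^2+t\psi(\rho+a)^2\\&-2\psi(\rho+a)b+(1+t\psi+\xi''_{[t]})b^2+2rb(\xi''_{[t]}-\xi'')+O(T^4t^2).\end{aligned}\tag{4.9}$$

Suppose first that $|\psi|\le\psi_0$, a small constant. Take $a=-t\psi/2$ and $b=\psi/2$. Using (4.3), and up to an error $O(\psi^2(T+|\psi|)^2)$,
$$J=-\frac{3t+t^3}{12}\psi^3+T\psi^2\Big[\frac{t^2+2t-1}4-(1+t)+\frac{(1+t)^2}{2(1+t^2)}\Big].$$
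Since $(1+t)/(1+t^2)\le5/4$, the bracket is at most $-1/4$. So the right side is at most $-\frac14\psi^2(|t\psi|+T)$. Because $|\psi|\le|t\psi|+2T$, this dominates the error when $\psi_0$ and $T$ are small.

Now suppose that $|\psi|>\psi_0$. Then $1+t=O(T)$, $\kappa_+\ge1+\psi_0$ and $\kappa_-=1+O(T)$. Take $a=b=\frac\rho2\cdot\frac{1-\kappa_+}{1+\kappa_+}$. Then (4.9) gives
$$J=-\tfrac12\log\kappa_++\frac{\kappa_+-1}{\kappa_++1}+O(T),$$
which is negative for small $T$. ∎

### 4.4 Proof of Proposition 7

Conditioning on a bounded value of $\nabla\tilde H_V(\sigma)$ adds to $H$ a function of four linear forms whose derivatives are bounded whp. By (R), whp over $\mathcal F_V$, (4.8) also holds for $Z'=Z\,\mathbf 1\{H\text{ regular}\}$.

Thicken $\mathcal B$ by $1/N$ and apply Lemma 4. This shows that each ball of radius $\ell$ contributes at most $e^{N(-\mathcal D(\mu)+C\sqrt\ell)}$ to $Z'$.

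If $|t|>1-\ell^2/2$, then $\sigma_2$ lies within $\ell$ of $m+\tau_1$ or $m-\tau_1$. So these pairs are negligible in $\mathbb EZ'^2$ once $C\sqrt\ell<\Sigma$. With Lemma 9, we get $\mathbb EZ'^2\lesssim(\mathbb EZ')^2$.

By the Paley–Zygmund inequality, $Z'\ge\frac12\mathbb EZ'$ with probability at least $e^{-\epsilon'N}$. On this event, the bound on single balls yields $e^{N(\Sigma-C\sqrt\ell)}$ points that are $\ell$-separated and satisfy $|\nabla H-\mu x|\le\vartheta$.

By Gaussian isoperimetry, whp the standard Gaussian coefficients of $H$ lie within distance $2\sqrt{\epsilon'N}$ of this event. Such a shift changes $\nabla H$ by at most $C\sqrt{\epsilon'}$, uniformly on $S$. Taking $\vartheta$ and $\epsilon'$ small completes the proof. ∎

## 5. The upper bound

Fix $h>0$ and $s_1\in(0,1)$. In this section, $\kappa,T,\beta$ are defined by (1.2) with $\xi'(q)$ and $\xi''(q)$ replaced by $s_1\xi'(q)$ and $s_1\xi''(q)$. The values $\xi_1',\xi_1''$ are unchanged. Put $\zeta=s_1\xi''(q)/\kappa$.

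**Proposition 10.** Let $\bar q\in(0,1)$ solve (1.3) with these definitions. Suppose that
$$(h^2+s_1\xi')\,\zeta\le q\kappa\quad\text{at }q=\bar q,\tag{5.1}$$
$$\frac{\xi'''}{\xi''}<\frac{1-\zeta^2}q+\frac{2(1-\zeta)}\lambda\quad\text{for all }q\in[\bar q,1).\tag{5.2}$$
Then $\overline\Sigma\le\frac12[\log(1+T)-T(1-\beta)]$, evaluated at $\bar q$.

### 5.1 A partition function

Let $z,z'$ be independent $N(0,I/N)$ vectors, and put $f_1=h^2+\xi_1'$. Fix small $\epsilon,\eta_0>0$. Let $\Theta$ be the set of $\theta=(s,b,\eta,\mu,\gamma)$ with
$$s\ge0,\qquad b\ge h,\qquad b^2+s\xi_1'\le h^2+s_1\xi_1',\qquad\eta\ge\eta_0,\qquad\mu,\gamma\in\mathbb R .$$

For $\sigma\in S$ set
$$K_\sigma=(f_1-b^2-s\xi_1')I+(1-s)\xi_1''\,\sigma\sigma^T\succeq(1-s_1)\xi_1'I,$$
$$y=K_\sigma^{-1}\big(\mu\sigma-\sqrt s\,\nabla H^0(\sigma)-bz\big),\qquad\omega=\frac{\gamma-\sigma\cdot z}\epsilon .$$
Define
$$W(\sigma)=\det(2\pi K_\sigma/N)^{-1/2}\exp N\Big(-\tfrac12y\cdot K_\sigma y-\tfrac\epsilon2\omega^2+\sqrt\eta\,\sigma\cdot z'-\tfrac\eta2\Big),$$
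$$\Phi_N(\theta)=\frac1N\,\mathbb E\log\int_SW\,d\sigma .$$

Put $R=1+\mu^2+\gamma^2+\eta$. Whp $\sup_\sigma(|y|+|\omega|)\le C\sqrt R$, and this supremum has bounded moments of all orders. By the Gaussian Poincaré inequality, $\log\int W$ has variance $O(N)$, locally uniformly in $\theta$.

We first show that
$$\overline\Sigma\le\limsup_N\sup_{|\mu|,|\gamma|\le C}\big[\Phi_N(s_1,h,\eta_0,\mu,\gamma)+\mathcal D(\mu)\big]+C\sqrt{\eta_0}.\tag{5.3}$$
Write $H^0=\sqrt{s_1}H_1+\sqrt{1-s_1}H_2$ with independent copies $H_1,H_2$, and take $u=z/|z|$. If $H$ is regular, all its critical points satisfy $|\mu_H|\le C$ and $|\det A_H^S|\le e^{N\mathcal D(\mu_H)+o(N)}$.

Count the critical points with these two properties by the Kac–Rice formula, conditionally on $H_1$ and $z$. The conditional density of $\nabla H(\sigma)$ at $\mu\sigma$ is the Gaussian factor in $W$ at $s=s_1$ and $b=h$, up to a factor $e^{o(N)}$. Markov's inequality, a fine finite grid in $(\mu,\gamma)$, and the variance bound then give (5.3).

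### 5.2 The comparison function

For $\theta\in\Theta$ and $q\in[\bar q,1)$, put $\lambda=1-q$, $f=b^2+s\xi'(q)$ and $\Lambda=f_1-f$. Define
$$\mathcal P(\theta,q)=\frac12\Big[1+\log\frac\lambda\Lambda+\frac q\lambda-\frac f\Lambda-\eta q\Big]+\max_{\bar\gamma,w}\min_{r_1}U,$$
where
$$U=-\frac{\bar\gamma^2}{2\lambda}-\frac{(\gamma-\bar\gamma)^2}{2\epsilon}+b\bar\gamma w-\mu r_1+\tfrac12\xi_1''r_1^2+\Lambda r_1w-\tfrac12(\Lambda-\lambda s\xi')w^2-\tfrac12s\xi''(r_1-\lambda w)^2 .$$
We have $\xi_1''-s\xi''\ge(1-s_1)\xi_1''$ and $\Lambda-\lambda s\xi'\ge(1-s_1)\xi_1'$. So for small $\epsilon$, the function $U$ is uniformly convex in $r_1$ and uniformly concave in $(\bar\gamma,w)$.

At the unique saddle point, set
$$\omega=\frac{\gamma-\bar\gamma}\epsilon,\qquad c=q,\qquad r=r_1-\lambda w,\qquad d=\frac f{\Lambda^2}+2wr-qw^2,\qquad Q=\begin{pmatrix}c&r\\r&d\end{pmatrix}.$$
Then $|\omega|+|r|+|r_1|\le C\sqrt R$ and $|d|\le CR$. Differentiation and stationarity in $\bar\gamma$ give
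$$\begin{gathered}\partial_s\mathcal P=-\tfrac12\Xi(Q),\qquad\partial_\eta\mathcal P=-\tfrac c2,\qquad\partial_\mu\mathcal P=-r_1,\qquad\partial_\gamma\mathcal P=-\omega,\\ \partial_b\mathcal P=\omega(r_1-r)-bd,\qquad\gamma=\epsilon\omega+\omega(1-c)+b(r_1-r).\end{gathered}\tag{5.4}$$

The comparison argument needs $Q\succeq0$, which can fail for general $q$. We therefore restrict $q$ to
$$\mathcal Q(\theta)=\{q\in[\bar q,1):\chi\le1\},\qquad\chi=\frac{s\xi''\lambda^2f}{q\Lambda^2}.$$

**Lemma 11.** If $q$ minimizes $\mathcal P(\theta,\cdot)$ over $\mathcal Q(\theta)$, then $\chi<1$ and $Q\succeq0$.

*Proof.* Let $\zeta_\theta=s\xi''\lambda/\Lambda$, which is at most $\zeta$. At a point where $\chi=1$, (5.2) gives
$$\partial_q\log\chi=\frac{\xi'''}{\xi''}-\frac{1-\zeta_\theta^2}q-\frac{2(1-\zeta_\theta)}\lambda<0 .$$
Also $\chi\to0$ as $q\to1$. So $\mathcal Q(\theta)$ is an interval $[q_*,1)$, and $\partial_q\mathcal P\ge0$ at a minimizer.

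Differentiating $\mathcal P$ in $q$ gives
$$2\lambda^2\partial_q\mathcal P=q-\bar\gamma^2-\lambda^2\big[\eta+s(\xi'w^2+2\xi''wr+\xi''d+\xi'''r^2)\big].$$
Stationarity in $w$ gives $\Lambda(qw-r)=b\bar\gamma+\lambda s(\xi'w+\xi''r)$. By Cauchy–Schwarz and the inequality $(\xi'')^2\le\xi'(\xi''/q+\xi''')$,
$$\frac{\Lambda^2(qw-r)^2}f\le\bar\gamma^2+\lambda^2s\big[\xi'w^2+2\xi''wr+(\xi''/q+\xi''')r^2\big].$$
Since $d-r^2/q=f/\Lambda^2-(qw-r)^2/q$, we conclude that
$$0\le2\lambda^2\partial_q\mathcal P\le\frac{q\Lambda^2}f(1-\chi)\Big(d-\frac{r^2}q\Big)-\lambda^2\eta .$$
As $\eta>0$ and $\chi\le1$, both claims follow. ∎

At $s=0$ we have
$$\Phi_N(\theta)\le\mathcal P(\theta,q)+o(1),\tag{5.5}$$
locally uniformly. To see this, slice the sphere by $\bar\gamma=\sigma\cdot z$ and $a=\sigma\cdot z'$. A slice has exponential rate
$$\frac12\log\frac{e(1-\bar\gamma^2-a^2)}\Lambda-\frac{b^2(1-\bar\gamma^2)}{2\Lambda}-\frac{(b\bar\gamma-\mu)^2}{2(\Lambda+\xi_1'')}-\frac{(\gamma-\bar\gamma)^2}{2\epsilon}+\sqrt\eta\,a-\frac\eta2 .$$
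Use $\log x\le\log\lambda+x/\lambda-1$ and maximize over $a$ and $\bar\gamma$. The result is $\mathcal P$.

### 5.3 Comparison at a contact point

**Lemma 12.** We have $\Phi_N(\theta)\le\mathcal P(\theta,q)+o(1)$ for $\theta\in\Theta$ and $q\in\mathcal Q(\theta)$, locally uniformly.

We use the following result [P, Theorems 3 and 4]. Consider the limiting array of $2\times2$ overlap matrices $\mathsf R_{\ell\ell'}$ of bounded vector spins, with constant self-overlap. Suppose that it satisfies the Ghirlanda–Guerra identities for all the kernels
$$\prod_{i\le k}\langle\mathsf R_{\ell\ell'}^{\circ p}a_i,a_i\rangle^{n_i},\qquad p,k,n_i\ge1,\quad a_i\in(\mathbb Q\cap[-1,1])^2,$$
where $\circ$ denotes the entrywise power. Then $\mathsf R_{12}$ is almost surely symmetric and PSD, and it is a nondecreasing function of its trace.

*Proof of Lemma 12.* Let $\Pi=\vartheta e^{Ks}R^2$, where $K$ is a large constant chosen at the end. If the claim fails, then for some $\vartheta>0$,
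$$\limsup_N\ \max_{\theta\in\Theta,\ q\in\mathcal Q(\theta)}(\Phi_N-\mathcal P-\Pi)>0.$$
We have $\Phi_N\le C$ and $\mathcal P\ge\frac12(\log\lambda+q/\lambda)-CR$. So the maximizers stay in a compact set, with $q$ bounded away from 1. By (5.5), they have $s>0$.

**Step 1: perturbation.** Let $X_1,X_2,\dots$ be independent Gaussian polynomials in $(\sigma,y/\sqrt{1+|y|^2})$ whose covariances enumerate the kernels above. Let $O_1,O_2,O_3$ be the arctangents of $|y|^2$, $\sigma\cdot y$ and $\omega$. For fixed $n$, add to $\log W$ the term
$$N^{3/8}\sum_{j\le n}t_jX_j+N^{3/4}\sum_{j\le3}t_{-j}O_j,\qquad t_j\in[0,2].$$
Subtract the penalty $N^{-1/4}\sum_jC_j(t_j-1)^2$ from the objective, and maximize over $t$ as well. This changes the maximum by $o(1)$, so the conclusions above about the maximizers persist.

Since $\partial_{t_j}\Phi_N=O(N^{-1/4})$, large constants $C_j$ force $t_j\in[\frac12,\frac32]$ at a maximizer. There, the convex function $t_j\mapsto N\Phi_N$ lies below a tangent parabola of curvature $O(N^{3/4})$.

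Consider the term of the Hamiltonian that multiplies $t_j$. The curvature bound shows that its mean Gibbs variance is $O(N^{3/4})$. Its Gibbs mean fluctuates by $O(N^{5/8})$ in $L^1$. This follows from convexity, by taking difference quotients with step $N^{-1/8}$ and using the $O(N)$ variance of the log-partition function. So the total fluctuation of this term is $o(N^{3/4})$.

Consequently $|y|^2$, $\sigma\cdot y$ and $\omega$ concentrate. Gaussian integration by parts in $X_j$ then gives the Ghirlanda–Guerra identities for the first $n$ kernels.

Pass to subsequential limits, first in $N$ and then in $n$. Let $r_1'$ and $\omega'$ be the limits of $\sigma\cdot y$ and $\omega$. Let $Q_{12}$ be the limiting overlap matrix of two replicas of $(\sigma,y)$, and put
$$Q'=\mathbb EQ_{12}=\begin{pmatrix}c'&r'\\r'&d'\end{pmatrix}.$$
By Panchenko's theorem, $Q_{12}$ takes values in a totally ordered set of PSD matrices. For an independent copy $\tilde Q$, therefore,
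$$(Q_{12}-\tilde Q)\otimes(Q_{12}^{\otimes k}-\tilde Q^{\otimes k})\succeq0.$$
By induction $\mathbb EQ_{12}^{\otimes p}\succeq Q'^{\otimes p}$. Then (4.1) gives $\mathbb E\,\Xi(Q_{12})\ge\Xi(Q')$.

**Step 2: derivatives.** Integrate by parts in $H^0$, $z$ and $z'$. The variation of $K_\sigma$ cancels the one-replica terms that come from the variance of $\sqrt s\,\nabla H^0+bz$. The perturbation has first and second derivatives in $(y,\omega)$ of norm $O(N^{7/8})$, so it contributes only $O(N^{-1/8})$. In the limit,
$$\begin{gathered}\partial_s\Phi=-\tfrac12\mathbb E\,\Xi(Q_{12})\le-\tfrac12\Xi(Q'),\qquad\partial_\eta\Phi=-\tfrac{c'}2,\qquad\partial_\mu\Phi=-r_1',\qquad\partial_\gamma\Phi=-\omega',\\ \partial_b\Phi=\omega'(r_1'-r')-bd',\qquad\gamma=\epsilon\omega'+\omega'(1-c')+b(r_1'-r').\end{gathered}\tag{5.6}$$
The last identity comes from integrating the mean of $\sigma\cdot z$ by parts.

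**Step 3: first-order conditions.** At a maximizer, $q$ minimizes $\mathcal P(\theta,\cdot)$. By Lemma 11, $Q\succeq0$ and $\chi<1$. So we may vary $\theta$ within $\Theta$ while keeping $q$ fixed.

Varying $\mu$ and $\gamma$, and increasing $\eta$, gives
$$|r_1'-r_1|+|\omega'-\omega|\le C\Pi/\sqrt R,\qquad c'-c\ge-C\Pi/R .$$
We may also decrease $s$, keeping either $b$ or $b^2+s\xi_1'$ fixed. With $\nu=(\partial_b\Phi-\partial_b\mathcal P)_+/b$, these two variations give
$$\Xi(Q)-\Xi(Q')\ge2K\Pi+\xi_1'\nu .$$
Put $Q''=Q'+\nu E_{22}$. Since $\Xi(Q'')\le\Xi(Q')+\xi_1'\nu$, we obtain
$$\Xi(Q)-\Xi(Q'')\ge2K\Pi.\tag{5.7}$$

Let $D=Q''-Q$ and $v=(\omega,b)^T$. Comparing (5.4) with (5.6) gives
$$D_{11}\ge-C\Pi/R,\qquad|(Dv)_1|\le C\Pi/\sqrt R,\qquad(Dv)_2\ge-C\Pi .$$
Express the quadratic form $D$ in the basis $(e_1,v)$, and use $b\ge h$ and $|\omega|\le C\sqrt R$. This yields
$$D\succeq-C\,\Pi\operatorname{diag}(1/R,1).$$

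On the segment from $Q$ to $Q''$, the matrix $\nabla\Xi$ is PSD, with diagonal entries at most $CR$ and $C$. Hence $\Xi(Q'')-\Xi(Q)\ge-C\Pi$. The constant $C$ does not depend on $K$ or $\vartheta$, so this contradicts (5.7) when $K>C$. ∎

### 5.4 Conclusion

*Proof of Proposition 10.* At $s=s_1$ and $b=h$, condition (5.1) says that $\bar q\in\mathcal Q(\theta)$. Combine (5.3), Lemma 12 and (2.1). In $U$, choose $r_1=\mu/(2\xi_1'')$, and then maximize over $\gamma$, $\bar\gamma$ and $\mu$. This gives
$$\overline\Sigma\le\frac12\Big[\log\frac{\xi_1''}\kappa+\frac{q\kappa-f}{\lambda\kappa}\Big]+\sup_w\frac{\lambda w^2}2\big[f-q\kappa-\lambda\beta(\kappa+s_1\xi'')\big]+C\sqrt{\eta_0},$$
evaluated at $\bar q$. By (1.3), the second bracket vanishes and the first term equals $\frac12[\log(1+T)-T(1-\beta)]$. Let $\eta_0\downarrow0$. ∎

*Proof of Theorem 3.* The lower bound and the expansion of $\Sigma_{\rm RS}$ were proved in Section 4.

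For the upper bound, take $s_1=1-\varepsilon$ with $0<\varepsilon\le K_0\Delta^3$, where $K_0$ is a constant. For $\lambda\asymp\Delta$, this changes $\kappa$ by $O(\varepsilon/\Delta)$. By the intermediate value theorem, the modified equation (1.3) has a solution $\bar q$ within $O(\varepsilon/\Delta)$ of the original one. At $\bar q$,
$$T=\Delta+O(\Delta^2),\qquad\zeta=1-T+O(T^2),\qquad\beta=\tfrac T2+O(T^3),\qquad f=q\kappa+O(T^2).$$
So (5.1) holds, and the bound in Proposition 10 equals $\Delta^3/6+O(\Delta^4)$. For fixed $h$, this bound tends to $\Sigma_{\rm RS}$ as $\varepsilon\downarrow0$.

It remains to check (5.2). Let $\zeta_0\ge\zeta$ be the value of $\zeta$ at $s_1=1$. Taylor expansion gives
$$\frac{\xi'''}{\xi''}-\frac{1-\zeta_0^2}q-\frac{2(1-\zeta_0)}\lambda=\lambda\,\frac{3(\xi_1''')^2-2\xi_1''\xi_1''''-6\xi_1''\xi_1'''}{6(\xi_1'')^2}+O(\lambda^2).\tag{5.8}$$
Under (1.5), this is negative for small $\lambda$. Then (5.2) holds for every small $\varepsilon$, and letting $\varepsilon\downarrow0$ proves (b).

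For a general mixture, take $\varepsilon=K_0\Delta^3$. Replacing $\zeta_0$ by $\zeta$ lowers the left side of (5.8) by at least $c\min(1/\lambda,\varepsilon/\lambda^2)$. On $[\bar q,1)$ we have $\lambda\le C\Delta$. So for $K_0$ large and then $\Delta$ small, this decrease exceeds the right side of (5.8). Hence (5.2) holds, which proves (a). ∎
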